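\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}

\renewcommand{\bold}[1]{\medskip \noindent {\bf #1 }\nopagebreak}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\hgt}{ht}

\title[Rank greater than half the genus]{Affine invariant submanifolds of rank greater than half the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

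\begin{document}
\maketitle

\section{Introduction}

\bold{General context.} The group $GL^+(2,\bR)$ acts on each stratum of translation surfaces, and many properties of an individual surface are governed by the closure of its orbit. These closures are affine invariant submanifolds \cite{EM,EMM} and are algebraic \cite{Fi1}. Their size is measured by rank, which is at most the genus $g$.

Mirzakhani and Wright showed that an orbit closure of rank $g$ is a component of a stratum or a hyperelliptic locus \cite{MW2}. Apisa and Wright extended the classification to rank at least $\frac g2+1$ \cite{AW1}. Below that bound translation covers begin to appear, and at rank $\frac g2$ there are examples that come from no covering construction. For the one remaining rank, $\frac g2+\frac12$, Apisa and Wright proposed an answer, their Almost High Rank Conjecture. This paper proves it.

\bold{Statement of main results.} A \emph{quadratic double} is the locus of holonomy double covers of all surfaces in a component of a stratum of quadratic differentials. Hyperelliptic loci are the quadratic doubles of genus zero strata.

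\begin{thm}\label{T:main}
Let $\cM$ be an affine invariant submanifold of genus $g$ surfaces with $\rank(\cM)>\frac g2$. Then $\cM$ is one of the following:
\begin{enumerate}
\item a connected component of a stratum;
\item a quadratic double;
\item a component of the locus of unramified double covers of the surfaces in $\cN$, where $\cN$ is a component of a stratum or a hyperelliptic locus in genus $\frac{g+1}2$.
\end{enumerate}
\end{thm}

Filip's theorem on real multiplication \cite[Theorem 7.3]{Fi2} turns this into a statement about Jacobians.

\begin{thm}
If $\cM$ is not on this list, then for each $(X,\omega)\in\cM$ the form $\omega$ lies in an eigenspace of dimension at most $\frac g2$ of a self-adjoint endomorphism of the Jacobian of $X$.
\end{thm}

Theorem \ref{T:main} also completes the case of rank at least $3$ in genus $5$.

\begin{cor}
In genus at most $5$, every affine invariant submanifold of rank at least $3$ is on the list in Theorem \ref{T:main}.
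\end{cor}

\bold{The bound is sharp.} In every even genus, double covers branched over two points give loci of rank $\frac g2$ that are not on the list. Adding all loci of covers to the list would not help. The non-arithmetic eigenform loci in genus $2$ \cite{Mc} and the gothic locus in genus $4$ \cite{MMW} have rank $\frac g2$, and they are not loci of covers of strata.

\bold{Relation to previous results.} The new content of Theorem \ref{T:main} is the case $g=2\rank(\cM)-1$. It was known in genus $3$ \cite{AN} and in the minimal strata $\cH(2g-2)$ \cite{AW1}. Recent related work includes a classification of arithmetic rank $2$ loci in $\cH(6)$ \cite{SY} and inequalities between rank and rel \cite{Y}.

We use the theorem of Apisa and Wright and do not reprove it. The degenerations below are versions of the cylinder degenerations and double degenerations of \cite{AW1}, which were developed in part with Mirzakhani. Lemma \ref{L:over} is the overcollapsing technique of Apisa and Wright \cite{AW4}. Lemma \ref{L:product} is a version for logarithmic forms of an identity in \cite[Section 3]{Y}.

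The induction in \cite{AW1} shows that cylinders occur singly or in isometric pairs. This is false for some of the loci in (3), so we follow a different invariant. It is the reflection $J$ of $H_1(X,\bQ)$ in the tangent space of $\cM$. We prove that $J$ is integral, and the Torelli theorem then produces an involution of $X$.

\bold{Outline of the paper.} Section \ref{S:back} states the results we quote. Section \ref{S:prep} shows that if $J$ is not integral, then there is an obstruction space $B$ of dimension at least $2$ in homology mod $\ell$. It also constructs the degenerations we need. By induction, $B$ must be carried by the part of the surface that is collapsed. Sections \ref{S:rel} and \ref{S:norel} derive a contradiction when $\cM$ does and does not have rel. Section \ref{S:main} identifies $\cM$ from the involution, by an argument with products of differentials.

\bold{Open problems.} The strongest statement one could hope for is a positive answer to the following question from \cite{AW1}. We do not settle it in any genus above $5$.

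\begin{quest}
Is every affine invariant submanifold of rank at least $3$ a locus of covers of a stratum of Abelian or quadratic differentials?
\end{quest}

The first open case is rank $3$ in genus $6$. Our induction does not reach it, since it would pass through rank $2$ in genus $4$, which has not been classified.

\section{Background and notation}\label{S:back}

\bold{Definitions.} We often write $X$ for $(X,\omega)$. Marked points occur only on boundary surfaces. Let $\Sigma$ be the set of zeros and marked points, and let $T\subset H^1(X,\Sigma)$ be the tangent space of $\cM$. We identify $H^1(X,\Sigma)$ with $H_1(X\setminus\Sigma)$ by Poincar\'e duality, so that the map $p$ to absolute cohomology becomes the natural map to $H_1(X)$. The space $E=p(T)$ is symplectic \cite{AEM}, and $\rank(\cM)=\frac12\dim E$. Elements of $T\cap\ker p$ are \emph{rel vectors}, and $\cM$ \emph{has rel} if there is a nonzero one. If $\rank(\cM)>\frac g2$, then $T$ is defined over $\bQ$ \cite[Theorem 1.5]{W1}.

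Closed curves, and paths with endpoints in $\Sigma$, give linear functionals on $T$. Two saddle connections or cylinders are \emph{$\cM$-parallel} if their functionals are proportional. A surface is \emph{generic} if its parallel saddle connections are $\cM$-parallel. Generic surfaces are dense.

A \emph{class} is a maximal collection of $\cM$-parallel cylinders. A \emph{cross curve} of a cylinder is a saddle connection inside it that joins its two sides. A \emph{corner} is a sector of angle $\pi$ between consecutive horizontal separatrices at a point of $\Sigma$.

\bold{Cylinder deformations.} For a class $\cC$ with consistently oriented core curves $\gamma_i$ and heights $h_i$, put $\sigma_\cC=\sum h_i\gamma_i$. If $\cC$ is horizontal, this is represented by the restriction of $\Im\omega$ to $\cC$.

\begin{thm}[{\cite{W2}, \cite[Theorem 1.5, Corollary 1.6]{MW1}}]\label{T:cyl}\leavevmode
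\begin{enumerate}
\item Shearing or stretching a class stays in $\cM$. In particular $\sigma_\cC\in T$.
\item $\cM$ contains a horizontally periodic surface on which all rel vectors vanish on all horizontal saddle connections.
\item Suppose $\cM$ has no rel. Then the ratios of heights within a class are locally constant. Any element of $T$ that is a combination of core curves of parallel cylinders is a combination of the vectors $\sigma_\cC$.
\end{enumerate}
\end{thm}

The next lemma is a form of the cylinder proportion lemma of \cite{NW}. It is proved by evaluating the given element of $T$.

\begin{lem}\label{L:prop}
Let $Z$ be a subsurface bounded by horizontal saddle connections, and suppose the restriction of $\Im\omega$ to $Z$ lies in $T$. Then non-horizontal $\cM$-parallel saddle connections and core curves all have the same fraction of their length in $Z$.
\end{lem}

A cylinder is \emph{free} if it can be sheared and stretched by itself in $\cM$. We call $\cM$ \emph{geminal} if every cylinder on every surface is free or has a twin. A twin is a parallel cylinder that has the same height and circumference on all nearby surfaces, such that deforming the two equally stays in $\cM$.

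\bold{The boundary.} We use the partial compactification of \cite{MW1}. Suppose surfaces in $\cM$ converge to a possibly disconnected surface $(X',\Sigma')$. Then $X'\setminus\Sigma'$ is identified with a subsurface of $X\setminus\Sigma$, and $H^1(X',\Sigma')$ with a subspace of $H^1(X,\Sigma)$. This respects the intersection forms.

\begin{thm}[{\cite{MW1,CW}, \cite[Section 3]{AW1}}]\label{T:bdry}
The limit lies in an affine invariant submanifold $\cM'$ with tangent space $T\cap H^1(X',\Sigma')$. The image of this space in $H^1(X')$ is symplectic. Moreover $\cM'$ is uniquely a product of prime factors. In a prime factor, each component of the surface moves in an affine invariant submanifold whose rank equals that of the factor.
\end{thm}

Here \emph{prime} means not a product. Equivalently, the tangent space is not a direct sum of two subspaces supported on complementary nonempty sets of components.

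\bold{Marked points.} The following combines results of \cite{Ap,AW3}; see also \cite[Theorem 2.8]{AW1}.

\begin{thm}\label{T:marked}
Suppose that forgetting the marked points of $\cM'$ gives a component of a stratum or a quadratic double, of rank at least $2$, that does not consist of translation covers. For a non-hyperelliptic component of a stratum, the marked points are unconstrained. Otherwise each marked point is unconstrained, or is fixed by the holonomy involution, or belongs to a pair exchanged by it, and there are no further constraints. In particular, if $\cM'$ has no rel then it is geminal.
\end{thm}

\bold{Earlier classification results.} In the next theorem there are no marked points.

\begin{thm}\label{T:known}\leavevmode
\begin{enumerate}
\item[(a)] \textup{\cite{MW2}} If $\rank(\cM)=g$, then $\cM$ is a component of a stratum or a hyperelliptic locus.
\item[(b)] \textup{\cite[Theorem 1.1]{AW1}} If $\rank(\cM)\ge\frac g2+1$, then $\cM$ is a component of a stratum or a quadratic double.
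\item[(c)] \textup{\cite[Theorem 1.1]{AN}} Theorem \ref{T:main} holds for rank $2$ in genus $3$.
\item[(d)] \textup{\cite[Section 7]{AW1}} Suppose $\cM$ has rank at least $2$ and no rel. Suppose some surface has free cylinders $V$ and $H$ such that $V$ is \emph{nested} in $H$, meaning that $V\subset\overline H$ and $V$ crosses $H$ exactly once. Then $\cM$ is a component of a stratum or a quadratic double.
\item[(e)] \textup{\cite[Theorem 1.1]{AW2}} If $\cM$ is geminal of rank at least $2$, then it is a component of a stratum, is a quadratic double, or consists of translation covers of lower genus surfaces.
\item[(f)] \textup{\cite{Zh}} Let $\cN_1,\cN_2$ be components of strata or hyperelliptic loci in genus at least $2$. Let $\cN\subset\cN_1\times\cN_2$ be prime, with dense image in each factor. Then $\cN$ consists of pairs $((Z,\eta),(Z,\lambda\eta))$ for a fixed real $\lambda\neq0$.
\end{enumerate}
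\end{thm}

\section{Preparation for the proof of Theorem \ref{T:main}}\label{S:prep}

We induct on the dimension of $\cM$. By parts (b) and (c) of Theorem \ref{T:known}, we may assume the following.

\begin{ass}\label{A:ind}
$\cM$ has rank $r\ge3$ and genus $g=2r-1$, and Theorem \ref{T:main} holds in all smaller dimensions.
\end{ass}

\begin{lem}\label{L:cover}
Let $\cN$ have rank $k\ge2$ and genus less than $2k$. If a surface with dense orbit in $\cN$ is a translation cover of degree at least $2$, then $\cN$ has genus $2k-1$ and is as in Theorem \ref{T:main}(3).
\end{lem}

\begin{proof}
The orbit closure of the base has rank $k$, so the base has genus at least $k$. By Riemann--Hurwitz the base has genus exactly $k$, and the cover is unramified of degree $2$. Now apply Theorem \ref{T:known}(a).
\end{proof}

\bold{The reflection.} Let $\Lambda=H_1(X,\bZ)$. Let $P$ be the symplectic projection of $\Lambda\otimes\bQ$ onto $E$, and set
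$$J=2P-1,\qquad G=\{x\in\Lambda: Jx\in\Lambda\}.$$
For each locus in Theorem \ref{T:main}, $J$ or $-J$ is induced by an automorphism of $X$, so $G=\Lambda$. Most of the paper is the proof of the following.

\begin{prop}\label{P:int}
Under Assumption \ref{A:ind}, $G=\Lambda$.
\end{prop}

Until the end of Section \ref{S:norel} we suppose to the contrary that $G\ne\Lambda$. In particular $\cM$ is not on the list in Theorem \ref{T:main}. Fix a prime $\ell$ dividing the index of $G$, and let $B\subset\Lambda/\ell\Lambda$ be the annihilator of $G$ under the intersection form.

\begin{lem}\label{L:B}
$B$ is isotropic and $\dim B\ge2$.
\end{lem}

\begin{proof}
Since $P$ is self-adjoint, $\langle Jx,y\rangle \bmod\bZ$ is an alternating form on $\Lambda$ with values in $\bQ/\bZ$. Its radical is $G$. A finite Abelian group with a nondegenerate alternating form is isomorphic to $H\times H$ for some $H$. Thus $B\cong\operatorname{Hom}(\Lambda/G,\bZ/\ell)$ has positive even dimension.

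The group $G$ contains $\Lambda\cap E$ and $\Lambda\cap E^\perp$. These are saturated, so their reductions mod $\ell$ are each other's annihilators. Hence $B$ lies in the reduction of $\Lambda\cap E$, and so in the reduction of $G$. Therefore $B$ is isotropic.
\end{proof}

\bold{Collapsing a direction.} Let $X\in\cM$ be generic. Let $K$ be the union of all saddle connections and cylinders in one direction, which we rotate to be horizontal, and let $U=X\setminus K$. We call the saddle connections of this direction the \emph{edges} of $K$. We consider two situations.

\begin{itemize}
\item \emph{Type I.} Some real rel vector is nonzero on an edge, and hence on all edges. Then $K$ is a graph without cylinders, and no edge is a loop.
\item \emph{Type II.} $\cM$ has no rel, and $K$ contains cylinders. These form a class $\cC$, and we write $K=K(\cC)$ and $U=U(\cC)$.
\end{itemize}

In type II, let $c$ be the functional of a core curve and $t$ that of a cross curve. By Theorem \ref{T:cyl}(3), the functional of any path in $K$ is in the span of $c$ and $t$. In particular $U\neq\emptyset$. The space $T\cong E$ is symplectic, and the vector dual to $c$ is a multiple of $\sigma_\cC$. Let $v_t\in T$ be dual to $t$. Since $t(\sigma_\cC)\ne0$, the span of $\sigma_\cC$ and $v_t$ is symplectic, and $c(v_t)\neq0$.

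\begin{lem}\label{L:local}
Shear $\cC$ so that $t$ is vertical. Then $v_t$ is homologous in $X$ to a cycle carried by the union $\Gamma$ of the vertical saddle connections contained in $\overline\cC$.
\end{lem}

\begin{proof}
Each saddle connection in $\Gamma$ has functional proportional to $t$. Since $T$ is rational, $\overline\cC$ can be tiled by congruent rectangles. So if some vertical trajectory remains in $\overline\cC$ forever without meeting a zero, then $\overline\cC$ contains a vertical cylinder. By Lemma \ref{L:prop} it contains the whole class $\cD$ of that cylinder. Then $v_t$ is a multiple of $\sigma_\cD$, and the claim follows.

Otherwise, let the heights of $\cC$ tend to zero. The limit $X'$ has $X'\setminus\Sigma'\cong X\setminus(\Sigma\cup\Gamma)$, and its tangent space is $\ker t$. The vector $v_t$ lies in $\ker t$ and is orthogonal to it. By Theorem \ref{T:bdry} it is zero in $H^1(X')$. So $v_t$ is orthogonal to every closed curve in $X\setminus\Gamma$, as required.
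\end{proof}

Let $T_K\subset T$ be the subspace vanishing on all paths in $K$ with endpoints in $\Sigma$.

\begin{lem}\label{L:collapse}
The boundary of $\cM$ contains an affine invariant submanifold $\cM_K$ with tangent space $T_K$. It contains a surface $X_K$ obtained topologically from $U$ by filling each end with a point, which we call a \emph{node}. In type I, $\cM_K$ has rank $r$ and $p(T_K)=E$. In type II, $\cM_K$ has rank $r-1$ and no rel, and $T$ is the orthogonal sum of $T_K$ and $\operatorname{span}(\sigma_\cC,v_t)$.
\end{lem}

\begin{proof}
Replace $\Im\omega$ by a nearby rational class in $T$ that vanishes on the edges. The new surface is horizontally periodic and still contains $K$. Its other horizontal saddle connections are as long as we wish. We call it a \emph{periodic approximation}.

There is a vector $w\in T$ that agrees with $\omega$ on all paths in $K$. In type I take a real rel vector, and in type II take a complex combination of $\sigma_\cC$ and $v_t$. In both cases $w$ vanishes on closed curves in $U$, by Lemma \ref{L:local} in type II. So $w$ takes finitely many values on paths in $U$ with endpoints in $\Sigma$, and these values are bounded independently of the approximation. Also $\Im w$ vanishes on such paths, being zero or $\sigma_\cC$.

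Consider the path $\omega-sw$ for $0\le s<1$. It rescales $K$ by $1-s$. The horizontal cylinders in $U$ keep their heights and circumferences, and the horizontal saddle connections in $U$ keep length bounded below. So the path stays in $\cM$ and converges as $s\to1$ to a surface $X_K$ as described. The remaining claims follow from Theorem \ref{T:bdry}.
\end{proof}

\begin{lem}\label{L:transport}
Given a path in $\cM_K$ from $X_K$ to $X'$, there is a surface in $\cM$ obtained from $X'$ by surgery near its singular points, in which the nodes are replaced by a small horizontal copy of $K$. Horizontal cylinders of $X'$ persist with the same heights. Each corner at a node is replaced by a possibly empty chain of edges of $K$. Extending the path by a rotation through $\pi$ shifts these chains by one corner at each node.
\end{lem}

\begin{proof}
For $s$ near $1$, the surface $\omega-sw$ is obtained from $X_K$ by such a surgery, since $w$ vanishes on closed curves in $U$. By compactness the same surgery can be done continuously along the whole path. It adds $(1-s)w$ to the periods, so the resulting path stays in $\cM$. The heights do not change since $\Im w$ vanishes on paths in $U$.
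\end{proof}

Let $\delta(K)$ be $g$ minus the sum of the genera of the components of $X_K$. Let $L_K$ be the image of $H_1(K)$ in $\Lambda$. We regard $H_1(U)$ as a subgroup of $\Lambda$ by passing to its image. The following are standard facts about subsurfaces.
\begin{itemize}
\item $L_K$ is the annihilator of $H_1(U)$, both integrally and mod $\ell$.
\item Maximal isotropic subspaces of $L_K$ have dimension $\delta(K)$, both rationally and mod $\ell$. In particular $L_K$ has rank at most $2\delta(K)$.
\item If $U$ is connected, then $H_1(K)\cong L_K$.
\end{itemize}
The first of these gives
\begin{equation}\label{E:B}
H_1(U)\subset G\quad\Longrightarrow\quad B\subset L_K/\ell L_K .
\end{equation}

\section{Proof of Proposition \ref{P:int} when $\cM$ has rel}\label{S:rel}

Call $K$ \emph{admissible} if its direction is that of a cross curve on which some real rel vector is nonzero. Such a $K$ has type I.

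Admissible directions exist. On the surface in Theorem \ref{T:cyl}(2), a nonzero real rel vector takes the same nonzero value on all cross curves of some cylinder. This persists on nearby generic surfaces.

\begin{lem}\label{L:conn}
If $K$ is admissible, then $X_K$ is connected.
\end{lem}

\begin{proof}
Let $\cC$ be the class of the cylinder that is crossed. By Lemma \ref{L:prop}, $K\subset\overline\cC$. The class $\cC$ does not fill $X$. If it did, then by genericity every small deformation preserving its direction would be a deformation of its cylinders, and $\cM$ would have rank $1$. So some saddle connection $f$ separates $\cC$ from the rest of $X$. It is $\cM$-parallel to $\cC$ and is not crossed by $K$.

Suppose $T_K$ splits according to a partition $U=U_1\sqcup U_2$, with $f\subset U_1$. Since $\Im\omega\in T_K$, Lemma \ref{L:prop} applies to $U_1$. It shows that $U_2$ does not meet $\cC$. But every component of $U$ borders an edge of $K$, and so meets $\cC$.

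Thus $\cM_K$ is prime. Each component of $X_K$ therefore has genus at least $r$, and $g<2r$.
\end{proof}

\begin{lem}\label{L:three}
If $K$ is admissible, then it has at least three edges. Moreover, $\cM_K$ with marked points forgotten is a quadratic double of a stratum with at least six singularities of odd order.
\end{lem}

\begin{proof}
If $\delta(K)=0$, then $\Lambda=H_1(X_K,\bZ)$ with the same subspace $E$, and $G=\Lambda$ by induction. So $X_K$ has genus at most $2r-2$. Theorems \ref{T:known}(b) and \ref{T:marked} now describe $\cM_K$; it does not consist of translation covers, by Lemma \ref{L:cover}.

Suppose $\cM_K$ is a non-hyperelliptic component of a stratum. Then $H_1(U)\subset E$, so $\Lambda\cap E$ is unimodular and $G=\Lambda$. Hence we have a quadratic double, with involution $\iota$. The quotient has genus $h\le r-2$, so it has $2(r-h)+2\ge6$ singularities of odd order.

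Let $x$ be a closed curve in $X_K$ that avoids the singular and marked points and their images under $\iota$. Then $x-\iota x\in T_K$ by Theorem \ref{T:marked}, and $x+\iota x$ is orthogonal to $T_K$. Since $p(T_K)=E$, we get $Jx=-\iota x\in\Lambda$. So $H_1(U)\subset G$. By \eqref{E:B} and Lemma \ref{L:B}, $H_1(K)$ has rank at least $2$. A graph with this property and no loops has at least three edges.
\end{proof}

The next lemma contradicts Lemma \ref{L:three}, and so finishes the case with rel.

\begin{lem}
Some admissible direction has at most two edges.
\end{lem}

\begin{proof}
Start with any admissible $K$, and a real rel vector $v$ that is nonzero on its edges. Every component of a stratum of quadratic differentials contains a surface consisting of a single horizontal cylinder \cite{Zo}. Choose $X'\in\cM_K$ whose quotient $Y$ is such a surface. Place the marked points that can move at generic positions on the horizontal saddle connections.

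Each side of the cylinder of $Y$ is a cyclic word in the horizontal saddle connections. Since $Y$ has nontrivial holonomy, each side has a repeated letter. The only linear relation among the lengths of the letters is that the two sides have equal length.

Call a side \emph{symmetric} if the length of some proper subword is identically proportional to the circumference. Such a subword must contain each letter of that side exactly half as often as the side does. So every letter of that side occurs once in the subword and once in its complement. The corners around a singular point then alternate between these two halves, unless one of them is one of the two corners where the halves meet. Hence a symmetric side carries at most two singularities of odd order. There are at least six, so some side is not symmetric.

Apply Lemma \ref{L:transport} to $X'$, to get $X\in\cM$. It is the union of two horizontal cylinders $C,C'$ of equal height, or of a single one $C=C'$ if the two lifts merge along a side with only unmarked poles. Let $\sigma\in T_K\subset T$ be the sum of the core curves of these one or two cylinders. The core curves have the same functional $c$ on $T$, because they agree on $T_K$ and vanish on $v$.

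Each cylinder has a side lying over the side that is not symmetric. This side has at least two corners, and no proper arc between its corners has functional proportional to $c$. For arcs within one chain of edges of $K$, this is seen by evaluating on $v$. For all other arcs, it is seen by restricting to $T_K$. It follows that on any generic surface near $X$, this side of the cylinder has exactly one corner, and is not adjacent to $C$ or $C'$.

For surfaces near $X$ on which $C$ is horizontal, the smaller of the heights of $C$ and $C'$ is the minimum of $\int_e\Im\omega$ over the cross curves $e$ of these cylinders on $X$. Two of these cross curves differ by an edge of $K$, so $v$ is nonzero on one of them. Perturb $\Im\omega$ in a generic direction close to $v$ or $-v$. For one choice of sign, we get a generic surface on which the minimum $m$ is attained by a cross curve $e$ with $v(e)\ne0$. The direction of $e$ is admissible.

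Let $e'$ be a saddle connection parallel to $e$, so that $e'=\lambda e$ on $T$. Evaluating on $\sigma$ shows that $e'$ crosses $C\cup C'$ exactly $\lambda$ times. Its vertical extent is $\lambda m$, so it is contained in $\overline{C\cup C'}$. Whenever it crosses one of the cylinders, it must therefore end at the unique corner on the side described above. There is at most one such $e'$ for each cylinder.
\end{proof}

\section{Proof of Proposition \ref{P:int} when $\cM$ has no rel}\label{S:norel}

All directions collapsed in this section have type II. Call a class $\cC$ on a generic surface \emph{prime} if $\cM_{K(\cC)}$ is prime, and \emph{connected} if $U(\cC)$ is connected. We will show that every prime class is connected with $\delta\ge3$, and conclude that $\cM$ is geminal.

\begin{lem}\label{L:nested}
If $\cC$ is connected, then $H_1(\overline\cC)$ has rank at least $3$. In particular $\delta(K(\cC))\ge2$.
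\end{lem}

\begin{proof}
Let $N$ be a regular neighborhood of $\overline\cC$. By Lemma \ref{L:local}, each core curve has nonzero intersection number with a cycle in $N$. So each component of $N$ has positive genus. If the lemma fails, then $N$ is a torus with one hole.

Two disjoint core curves in $N$ bound an annulus, which contains no zeros by Gauss--Bonnet. So they belong to the same cylinder. Thus $\cC$ is a single free cylinder $C$. By Lemma \ref{L:prop} and the same argument, every cylinder contained in $\overline C$ is free.

If some edge lies on both sides of $C$, then the cylinder passing once through $C$ and this edge is free and nested in $C$. This contradicts Theorem \ref{T:known}(d).

Otherwise $\partial C$ is a connected graph with first Betti number $2$, and is the union of two circuits with no common edge. So it consists of two embedded circles meeting at one vertex $x$. Suppose there is another vertex $y$. Shear $C$ so that a cross curve $t$ from $x$ to $y$ is vertical. Every vertex other than $x$ meets at most one vertical cross curve, and there is no vertical loop at $x$. So the graph $\Gamma$ of Lemma \ref{L:local} is a forest, which is impossible since $v_t\ne0$.

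Hence each side of $C$ is a single saddle connection. Make a cross curve horizontal and pass to a nearby horizontally periodic surface. Exactly one horizontal cylinder $H$ meets $C$, and $C$ is nested in $H$. By Lemma \ref{L:prop}, $H$ is free. This again contradicts Theorem \ref{T:known}(d).
\end{proof}

\begin{lem}\label{L:prime}
Let $C_0$ be a cylinder on $X\in\cM$. Arbitrarily near $X$ there is a generic surface with a prime class $\cC$ such that $C_0\subset U(\cC)$.
\end{lem}

\begin{proof}
We first describe how to produce new classes. Let $\cC$ be a class on a generic surface. On a periodic approximation, each component of $U(\cC)$ contains a horizontal cylinder $D$. It is not $\cM$-parallel to $\cC$, because $v_t$ vanishes on its core curve. On a nearby generic surface let $\cD$ be the class of $D$. By Lemma \ref{L:prop}, $K(\cD)$ misses the cylinders of $\cC$.

Applying this to the class of $C_0$ shows that any neighborhood of $X$ contains a generic surface with a class $\cC$ such that $C_0\subset U(\cC)$. Let $Z\subset U(\cC)$ be the union of the components in the prime factor containing $C_0$, and let $T_Z\subset T$ be the tangent space of this factor. Choose the surface and $\cC$ so as to maximize $\dim T_Z$.

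Suppose $Z\ne U(\cC)$, and produce $\cD$ as above from a component outside $Z$. When $\cC$ is horizontal, the restriction of $\Im\omega$ to $Z$ lies in $T_Z$. So $K(\cD)$ also misses $Z$, by Lemma \ref{L:prop}. Therefore $T_{K(\cD)}$ contains $T_Z$ and $\sigma_\cC$. Since $T_Z$ does not split, $Z$ lies in a single prime factor of $\cM_{K(\cD)}$, whose tangent space $T'$ contains $T_Z$.

An edge on the boundary of $Z$ is a path in this factor, and its functional is a nonzero multiple of $c$. This functional vanishes on $T_Z$. It does not vanish on $T_{K(\cD)}$, which is symplectic and contains $\sigma_\cC$. So it does not vanish on $T'$. Thus $\dim T'>\dim T_Z$, contradicting maximality.
\end{proof}

Let $\cC$ be a horizontal class, sheared so that $\overline\cC$ contains no vertical saddle connection. Let $f$ be a horizontal saddle connection between $\cC$ and the rest of the surface. Define $a(f)$ to be the greatest length of a vertical segment in $\overline\cC$ from an interior point of $f$ to a zero, or $0$ if there is none. For a given $f$, one can choose the shear so that $a(f)>0$. Put $a(f)=0$ if $f$ does not border $\cC$. For a horizontal cylinder $D\notin\cC$, let $a(D)$ be the maximum of $a$ on its top plus the maximum of $a$ on its bottom. Write $\hgt(D)$ for its height.

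\begin{lem}\label{L:over}
If $D$ and $D'$ are $\cM$-parallel, then $a(D)/\hgt(D)=a(D')/\hgt(D')$.
\end{lem}

\begin{proof}
Consider the path $\omega-s\sqrt{-1}\,\sigma_\cC$. The cylinders of $\cC$ collapse at $s=1$, but no zeros collide, so the path continues in the stratum and hence in $\cM$. At $s=1$, the zero at the end of a segment as above lands on $f$. At $s=1+\varepsilon$ it has crossed $f$ by $\varepsilon$ times the length of the segment. So $D$ then has height $\hgt(D)-\varepsilon a(D)$. Now use Theorem \ref{T:cyl}(3).
\end{proof}

\begin{prop}\label{P:top}
If $\cC$ is connected, then $H_1(U(\cC))\subset G$.
\end{prop}

\begin{proof}
Write $K=K(\cC)$. By Lemma \ref{L:nested}, $X_K$ has genus at most $2r-3$. So by induction $\cM_K$, with marked points forgotten, is on the list in Theorem \ref{T:main}.

Let $x$ be a closed curve in $U$. It is orthogonal to $\sigma_\cC$ and $v_t$. So $Px$ is the image in $H_1(X)$ of the orthogonal projection of $x$ to $T_K$. We must show that $2Px\in\Lambda$.

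Recall that $\cM_K$ has no rel. If it does not consist of translation covers, then Theorem \ref{T:marked} gives $2Px=2x$ or $2Px=x-\iota x$, where $\iota$ is the holonomy involution. Otherwise, by Lemma \ref{L:cover}, $\delta(K)=2$ and $X_K$ is an unramified double cover of a surface $Y$ of genus $r-1$. Let $\tau$ be the deck transformation. If $Y$ moves in a non-hyperelliptic component of a stratum, then there are no marked points by Theorem \ref{T:marked}, and $2Px=x+\tau x$.

It remains to treat the case where $Y$ moves in a hyperelliptic locus. Here all zeros and marked points lie over Weierstrass points.

\smallskip\noindent\emph{Step 1: a parity condition.} The hyperelliptic involution has two lifts $\iota_+$ and $\iota_-=\tau\iota_+$, and $\Delta=\{1,\tau,\iota_+,\iota_-\}$ is a Klein four group. The quotient $X_K/\Delta$ is a quadratic differential on $\bP^1$ that moves in a full stratum. It has $2r$ singularities, all of odd order. At most $r-2$ of them are zeros, so at least five are poles. Each singularity has two preimages, both fixed by $\iota_+$ or both fixed by $\iota_-$. We give it the corresponding \emph{sign}. Each sign occurs a positive even number of times.

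Choose $x$ to avoid all these preimages. Its projection to $T_K$ is $\frac14(1+\tau)(1-\iota_+)x$, so
$$2Px=x+\tau x-\tfrac12\sum_{\phi\in\Delta}\phi x .$$
Write the image of $x$ in the punctured sphere as $\sum a_{\bar z}\lambda_{\bar z}$, where $\lambda_{\bar z}$ is a loop around the singularity $\bar z$. Since $x$ is closed, the sum of the $a_{\bar z}$ of either sign is even. The cycle $\sum\phi x$ is the sum, over all preimages $z$ of singularities $\bar z$, of $a_{\bar z}$ times a loop around $z$. Loops around points that are not nodes vanish in $\Lambda$. If loops around nodes vanish too, we are done.

Otherwise $L_K$ has a nonzero radical, and so has rank $3$, since $\delta(K)=2$ and $L_K\otimes\bQ$ contains $\sigma_\cC$ and $v_t$. By Lemma \ref{L:nested} and its proof, a neighborhood of $\overline\cC$ is a torus with two holes, and $K$ is obtained from $\overline\cC$ by adding trees. Let $z_1,z_2$ be the nodes coming from the two holes, with images $\bar z_1,\bar z_2\in\bP^1$. Edges bordering $\cC$ occur at both of these nodes and at no others. Any other node comes from a tree, so it is a zero and the loop around it vanishes in $\Lambda$. The loops around $z_1$ and $z_2$ give opposite classes $\pm n$. Hence
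$$\sum_{\phi\in\Delta}\phi x=(a_{\bar z_1}-a_{\bar z_2})\,n\quad\text{in }\Lambda.$$
This is divisible by $2$ if $\bar z_1=\bar z_2$, or if $\bar z_1,\bar z_2$ have the same sign and no other singularity has that sign. We assume that neither holds, and derive a contradiction.

\smallskip\noindent\emph{Step 2: cylinders on the sphere.} Let $A$ be a set of singularities of total order $-2$. Its complement also has total order $-2$. In each of these two sets that does not consist of two poles, choose a zero. We claim that some surface in the stratum has a cylinder separating $A$ from its complement, each side of which is either a single loop at the chosen zero or the saddle connection joining the two poles.

To build one side, take a differential on $\bP^1$ with the given singularities and an extra double pole, placed very near the chosen zero if there is one. There it approximates a multiple of $z^{-2}(z-1)^kdz^2$, whose half-infinite cylinder is bounded by a single loop. Rescale the two sides to have equal circumference, truncate them, and glue. Genus zero strata with labelled singularities are connected, so we can reach this surface by moving in $\cM_K$.

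We only use sets $A$ with an even number of points of each sign. The open cylinder then has four lifts, permuted simply transitively by $\Delta$. Suppose $A$ consists of two poles, of sign $\epsilon$. Then the lifts are glued in pairs, exchanged by $\iota_\epsilon$, along circles containing one preimage of each pole. A pair forms a single \emph{tall} cylinder of twice the height, unless its circle contains $z_1$ or $z_2$.

Make these cylinders horizontal and apply Lemma \ref{L:transport}. They become $\cM$-parallel cylinders on a surface in $\cM$. By rotating, we can place an edge bordering $\cC$ at any chosen corner at $z_1$ or $z_2$. So Lemma \ref{L:over} gives:
\begin{itemize}
\item[$(*)$] If one of these cylinders has $z_1$ or $z_2$ on its boundary, then all of them do.
\end{itemize}

\smallskip\noindent\emph{Step 3: the contradiction.} Call the poles other than $\bar z_1,\bar z_2$ \emph{spare}. There are at least three. We may exchange $z_1$ and $z_2$ in what follows.

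\emph{Case 1: $\bar z_1$ is a zero with the same sign as two spare poles.} Let $A$ consist of these poles, and choose $\bar z_1$ on the other side. One tall cylinder has both its corners at $z_1$, and the other has both at $\tau z_1$. This contradicts $(*)$.

\emph{Case 2: $\bar z_1$ is a pole with the same sign as a spare pole.} Let $A$ consist of these two poles. We get two cylinders bordering $z_1$, and a tall cylinder containing $\tau z_1$. If there is a zero other than $\bar z_2$, choosing it on the other side contradicts $(*)$.

So suppose $\bar z_2$ is the only zero. If it has the same sign as $\bar z_1$, then by parity a second spare pole has this sign, and Case 1 applies to $\bar z_2$. If it has the opposite sign, then the corners of the tall cylinder $D'$ are at $z_2$ and $\tau z_2$, and one of the short cylinders $D$ has a corner at $z_2$. Shear $\cC$ so that the maximum $m$ of $a(f)$ over the edges at $z_2$ is positive. Rotate so that this maximum occurs at the corner of $D$. Then $a(D)\ge m\ge a(D')$ and $\hgt(D')=2\hgt(D)$, which contradicts Lemma \ref{L:over}.

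\emph{Case 3: neither of the above applies to $\bar z_1$ or to $\bar z_2$.} Then each $\bar z_i$ shares its sign with at most one spare pole. So they have the same sign, say negative. At least two other singularities are negative, and so one of them is a zero $\bar y$.

Suppose $\bar z_1$ is a zero. Let $k_i$ be the order of $\bar z_i$, and let $A$ consist of $\bar z_1$, $\bar z_2$ and $k_1+k_2+2$ positive poles. There are enough of these, because the number of poles is $4$ plus the total order of the zeros. Choose the zeros $\bar z_1$ and $\bar y$. Some lifts have a corner at $z_1$. The others have corners only at $\tau z_1$ and over $\bar y$. This contradicts $(*)$.

Finally, suppose both $\bar z_i$ are poles. Let $A=\{\bar z_1,\bar z_2\}$, and choose $\bar y$ on the other side. Dragging $\bar z_2$ around a positive singularity replaces the pair $(z_1,z_2)$ by $(z_1,\tau z_2)$. So we may assume $z_1$ and $z_2$ lie on the same circle. The other circle then lies in a tall cylinder with corners only over $\bar y$. This contradicts $(*)$.
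\end{proof}

\begin{lem}\label{L:twocomp}
Every prime class is connected.
\end{lem}

\begin{proof}
Let $\cC$ be prime and not connected, and write $K=K(\cC)$. Each component of $X_K$ has genus at least $r-1$, and $\delta(K)\ge1$. So there are two components, each of genus $r-1$, and $\delta(K)=1$. Note that this holds for any prime class that is not connected. We get an orthogonal splitting $\Lambda=\Lambda_1\oplus\Lambda_2\oplus L_K$, where $\Lambda_i$ is the homology of the $i$-th component and $L_K\subset E$ has rank $2$.

By parts (a) and (f) of Theorem \ref{T:known}, we can identify $\Lambda_1$ with $\Lambda_2$ so that $E$ is spanned by $L_K$ and the vectors $(bx,ax)$. Here $a,b$ are nonzero, and can be taken to be coprime integers because $E$ is rational. On $\Lambda_1\oplus\Lambda_2$,
$$P(x,y)=\frac{1}{a^2+b^2}\big(b(bx+ay),\,a(bx+ay)\big).$$
If $|a|=|b|$ then $G=\Lambda$. So $a^2+b^2$ has an odd prime factor $\ell'$. Elements of $G$ satisfy $bx+ay\equiv0\pmod{\ell'}$, and the intersection form on $\Lambda_1\oplus\Lambda_2$ vanishes mod $\ell'$ on such pairs. Therefore the intersection form on $G$ has rank at most $2$ mod $\ell'$.

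Use Lemma \ref{L:prime} to find a prime class $\cD$ disjoint from $\cC$ on a nearby surface. By Lemma \ref{L:prop}, each core curve of $\cD$ misses $K$. It therefore lies in $\Lambda_1$ or $\Lambda_2$, and so does not lie in $E$. But $\sigma_\cD$ is a nonzero element of $E$. So these core curves span a space of dimension at least $2$. Thus $\delta(K(\cD))\ge2$, and $\cD$ is connected. By Proposition \ref{P:top}, $G$ contains the homology of a subsurface of genus at least $r-1\ge2$. This is a contradiction.
\end{proof}

\begin{lem}\label{L:drop}
Every prime class $\cC$ has $\delta(K(\cC))\ge3$.
\end{lem}

\begin{proof}
Let $\gamma$ be a core curve of $\cC$. By Lemma \ref{L:prime}, there is a prime class $\cD$ on a nearby surface with $\gamma\subset U(\cD)$. Both classes are connected, so Proposition \ref{P:top} applies to both. In particular $\gamma\in G$, so $\gamma$ is orthogonal to $B$.

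The curve $\gamma$ has nonzero holonomy on $X_{K(\cD)}$, so it is nonseparating there. Some closed curve in $U(\cD)$ therefore crosses it exactly once. That curve lies in $G$, so $\gamma\notin B$.

By Lemma \ref{L:B} and \eqref{E:B}, $B$ and $\gamma$ span an isotropic subspace of dimension at least $3$ in the reduction of $L_{K(\cC)}$ mod $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:int}]
The case with rel was done in Section \ref{S:rel}, so assume $\cM$ has no rel. Let $C_0$ be any cylinder on any surface in $\cM$. Pass to a nearby generic surface with a prime class $\cC$ such that $C_0\subset U(\cC)$, and write $K=K(\cC)$. By Theorem \ref{T:cyl}(3), the class of $C_0$ is unchanged by such deformations.

Stretch the class of $C_0$ by a large generic amount. This does not affect $K$. The collapse in Lemma \ref{L:collapse} changes the height of $C_0$ by a bounded amount, since $w$ is bounded on paths in $U$. So $C_0$ survives on $X_K$.

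By Lemmas \ref{L:twocomp} and \ref{L:drop}, $X_K$ is connected of genus at most $2r-4$. Also $\cM_K$ has rank $r-1$ and no rel. So it is geminal, by Theorem \ref{T:known}(b), Lemma \ref{L:cover} and Theorem \ref{T:marked}. Hence $T_K\subset T$ contains either the core curve of $C_0$, or its sum with the core curve of a twin. By Theorem \ref{T:cyl}(3), either $C_0$ is free in $\cM$, or its class consists of two cylinders of equal height. In the second case the circumferences are equal as well, since their ratio is constant.

Thus $\cM$ is geminal. By Theorem \ref{T:known}(e) and Lemma \ref{L:cover}, it is on the list in Theorem \ref{T:main}. This contradicts $G\ne\Lambda$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:main}

We keep Assumption \ref{A:ind}, and fix $(X,\omega)$ with dense orbit in $\cM$. By Proposition \ref{P:int}, $J$ is a symplectic automorphism of $\Lambda$. It preserves the Hodge decomposition, because $E$ is a sub-Hodge structure \cite{Fi2}. By the Torelli theorem, $J$ or $-J$ is induced by an involution of $X$.

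If $J$ is induced by an involution, then that involution fixes $\omega$, and Lemma \ref{L:cover} finishes the proof. So assume $-J$ is induced by an involution $\iota$. We write $\pm$ for the eigenspaces of $\iota$. Then $\cM$ is contained in a quadratic double, and $E=H^1(X)^-$. The quotient $Y=X/\iota$ has genus $h=r-1\ge2$, and there are four branch points. Let $q$ be the quadratic differential on $Y$ that pulls back to $\omega^2$.

If $T=H^1(X,\Sigma)^-$, then $\cM$ is the whole quadratic double. Otherwise the next proposition and Lemma \ref{L:cover} complete the proof of Theorem \ref{T:main}.

\begin{prop}\label{P:quad}
If $T\ne H^1(X,\Sigma)^-$, then $Y$ has a hyperelliptic involution $j$ with $j^*q=q$. Consequently $(X,\omega)$ is a translation cover of degree at least $2$.
\end{prop}

The last sentence follows because $j$ then has a lift to $X$ that fixes $\omega$.

Let $V=H^0(X,K_X)^-$, which has dimension $r$. By Filip's splitting theorem \cite[Theorem 4.2]{Fi1}, the relative cohomology classes of the forms in $V$ lie in $T$. See \cite[Lemma 2.1]{Y} for this formulation.

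Let $W\subset H^1(X\setminus\Sigma)^-$ be the annihilator of $T$, and let $\nu=\dim W\ge1$. The annihilator of $V$ is $H^0(X,K_X(\Sigma))^-$. So $W$ is a space of meromorphic forms with at most simple poles. Each nonzero element of $W$ has a pole, since $E=H^1(X)^-$.

\begin{lem}\label{L:product}
If $\alpha\in V$ and $\beta\in W$, then the class of $\alpha\beta/\omega$ in $H^1(X\setminus\Sigma)$ annihilates $T$.
\end{lem}

\begin{proof}
Represent an element of $T$ by a smooth closed form $\eta$ that vanishes near $\Sigma$. For small real $s$, the form $\omega+s\eta$ defines a surface $X_s\in\cM$. Extend $\alpha$ to a smooth family of anti-invariant holomorphic forms $\alpha_s=f_s\cdot(\omega+s\eta)$ on $X_s$. Their relative classes lie in $T$. So does the class of the derivative at $s=0$, which is $\dot\alpha=\dot f\omega+(\alpha/\omega)\eta$.

The pairing of this class with $\beta$ is $\int_X\dot\alpha\wedge\beta$, because $\beta$ has only simple poles. Hence
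$$0=\int_X\dot\alpha\wedge\beta=\int_X\eta\wedge\frac{\alpha\beta}{\omega}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:quad}]
By Lemma \ref{L:product}, we can write $\alpha\beta/\omega=\beta'+dF$ with $\beta'\in W$ and $F$ an anti-invariant meromorphic function. Comparing orders of poles shows that $F\omega$ is holomorphic. It is also invariant, so it is pulled back from $Y$. Thus
\begin{equation}\label{E:prod}
(V/\omega)\cdot W\subset W\oplus d\big(H^0(Y,K_Y)/\omega\big).
\end{equation}
The right side has dimension $\nu+r-1$. At a general point, the elements of $V/\omega$ vanish to the orders $0,\dots,r-1$, and those of $W$ to the orders $0,\dots,\nu-1$. So the span of the products contains elements of each order $0,\dots,\nu+r-2$. Hence equality holds in \eqref{E:prod}.

Write $V=H^0(Y,K_Y\otimes L)$, where $L$ has degree $2$ and $L^2$ is the line bundle of the branch divisor.

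\emph{Suppose $\nu\ge2$.} Let $\beta_1,\beta_2\in W$ vanish to orders $\nu-2$ and $\nu-1$ at the general point above. Their products with $V/\omega$ vanish to order at least $\nu-2$, and so span a space of dimension at most $r+1$. The ratio $\beta_2/\beta_1$ is a map $Y\to\bP^1$ of degree at least $2$. Let $A$ be the pullback of $\mathcal O(1)$. The base point free pencil trick gives
$$h^0(K_Y\otimes L\otimes A^{-1})\ge2r-(r+1)=h.$$
A line bundle of degree at most $2h-2$ with $h$ independent sections is $K_Y$. So $L=A$.

Thus $Y$ is hyperelliptic and $L$ is the hyperelliptic pencil. All divisors in $|K_Y\otimes L|$ and $|L^2|$ are then invariant under the hyperelliptic involution $j$. Hence so is the divisor of $q$, and $j^*q=\pm q$. The minus sign would force $q$ to have odd order at all $2h+2\ge6$ Weierstrass points. But $q$ has only four points of odd order.

\emph{Suppose $\nu=1$,} and let $\beta$ span $W$. By equality in \eqref{E:prod}, for each $\gamma\in H^0(Y,K_Y)$ there is an $\alpha\in V$ with
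\begin{equation}\label{E:wr}
\omega\, d(\gamma/\omega)=\alpha\beta .
\end{equation}
Regard $\beta$ as a meromorphic section of $K_Y\otimes L$, which has degree $2h$. It has a pole, so it has at least $2h+1$ zeros on $Y$, counted with multiplicity.

Let $y$ be one of these zeros, and choose $\gamma$ with $\gamma(y)\ne0$. If $y$ were a branch point, the left side of \eqref{E:wr} would be nonzero at the point over $y$. If $y$ were any other zero of $q$, the left side would have a pole. So $q$ is regular and nonzero at $y$.

Now \eqref{E:wr} shows that $d(\gamma/\omega)$ vanishes at $y$, to at least the order of $\beta$, for every $\gamma$. So the canonical map of $Y$ is ramified at $y$ to at least that order. It follows that $Y$ is hyperelliptic, that $y$ is a Weierstrass point, and that $y$ is a simple zero of $\beta$.

For $\gamma(y)\neq0$, the function $q/\gamma^2$ has zero derivative at $y$, and $\gamma^2$ is $j$-invariant. Hence $q-j^*q$ vanishes to order at least $3$ at $y$. This quadratic differential therefore has at least $6h+3$ zeros, counted with multiplicity, and at most $8$ poles. Since $6h-5>4h-4$, it is identically zero.
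\end{proof}

\end{document}
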